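\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Ql{{\Q_\ell}}
\def\Qlbar{{\overline{\Q}_\ell}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\M{{\mathcal M}}
\def\G{\Gamma}
\def\m{{\mathfrak m}}
\def\s{{\mathfrak s}}
\def\Av{{\mathbb E}}
\def\perf{\mathrm{perf}}
\def\Ad{\mathrm{Ad}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sect{\operatorname{Sect}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\im{\operatorname{im}}
\newcommand\tr{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
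\newtheorem{bigtheorem}{Theorem}

\begin{document}

\title[Sections of universal hyperelliptic curves over any field]{On the section conjecture for universal hyperelliptic curves over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field and let $g\geq2$. We prove that the \'etale homotopy sequence of the universal $n$-pointed hyperelliptic curve of genus $g$ over $k$ has exactly $2n$ conjugacy classes of sections, both over the moduli stack and over its generic point. They come from the marked points and their hyperelliptic conjugates. More generally, the section conjecture holds for the generic member of every family whose base dominates $\cH_{g/k}$ with geometrically irreducible generic fiber. The field $k$ may be algebraically closed and may have any characteristic, including two, and the results concern the full profinite fundamental group. The same statements hold for $\M_{g/k}$ when $g\geq3$.
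\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $p\geq0$. Write $\cH_{g,n/k}$ for the moduli stack of hyperelliptic curves of genus $g$ with $n$ distinct ordered marked points, and $\cC\to\cH_{g,n/k}$ for the universal complete curve. It has $2n$ evident sections: the marked points $x_1,\dots,x_n$ and their images under the hyperelliptic involution $\iota$. For a family of curves $C\to T$, let $\Sect(C/T)$ be the set of continuous sections of $\pi_1(C)\to\pi_1(T)$ modulo conjugation by the kernel. Each section of $C\to T$ has a class in $\Sect(C/T)$, and the section conjecture asks whether every class arises from exactly one section.

The study of sections of universal curves begins with Hubbard \cite{Hu} and Earle and Kra \cite{EK}; an algebraic approach is due to Hain \cite{Hain}. Watanabe \cite{W1} treated the hyperelliptic case when $p=0$, $g\geq3$, and some $\ell$-adic cyclotomic character of $k$ has infinite image. He showed that there are only the $2n$ evident sections, and that the homotopy sequence does not split for $n=0$. For $n\geq1$ he proved a unipotent analogue of the section conjecture over number fields and local fields. He later determined the sections over $\mathbb C$ \cite{W2}, and Chen \cite{Chen} studied the topological problem. Recently Luo and Watanabe \cite{LW1} proved the full profinite conjecture for the generic curve over $\M_{g,n/k}$, where $g\geq3$, $n\geq1$ and $k$ is finitely generated over $\Q$. In \cite{LW2} they prove it over the function fields of powers of certain curves without real points. Both papers rest on Mochizuki's theorem on open homomorphisms \cite{Mo1}, which needs characteristic zero and a large Galois group.

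Our first result removes all hypotheses on $k$ and $g$ from \cite{W1}, and determines the sections of the full profinite fundamental group for every $n$.

\begin{bigtheorem}\label{A}
Let $k$ be any field, $g\geq2$ and $n\geq0$. Let $T$ be a nonempty open substack of $\cH_{g,n/k}$ or, if $n\geq1$, its generic point. Then the sections of $\cC_T\to T$ are $x_1,\dots,x_n,\iota x_1,\dots,\iota x_n$. Their classes are distinct, and they are all the elements of $\Sect(\cC_T/T)$.
\end{bigtheorem}

Our proof constructs a point from a section, and does not need a list of the points in advance. It therefore applies to much more general bases. Since $\pi_1$ does not see purely inseparable extensions, the points must be taken over the perfect closure $K^\perf$ of the function field $K$.

\begin{bigtheorem}\label{B}
Let $k$ be any field and $g\geq2$. Let $T$ be an integral scheme of finite type over $k$, and let $T\to\cH_{g/k}$ be a dominant morphism with geometrically irreducible generic fiber. Let $X$ be the resulting curve over $K=k(T)$. Then
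$$X(K^\perf)\to\Sect(X/K)$$
is a bijection.
\end{bigtheorem}

Now let $K/k$ be any finitely generated extension. Call a curve $X/K$ \emph{generic} if it is given by a dominant morphism $\Spec K\to\cH_{g/k}$. Let $\Omega\subset\bar K$ be the algebraic closure of its field of moduli over $k$. Over some finite extension $L$ of $K\Omega$, the curve $X$ becomes the base change of a curve $X_0/\Omega$. A section of $\pi_1(X)\to G_K$ then gives a homomorphism $G_L\to\pi_1(X_0)$. We call the section \emph{nonconstant} if, for some prime $\ell\neq p$, the image of $G_L$ in the maximal pro-$\ell$ quotient of $\pi_1(X_0)$ is nontrivial. This quotient is torsion free, so the choice of $L$ does not matter.

\begin{bigtheorem}\label{C}
Let $k$ be any field, and let $X$ be a generic curve over a finitely generated extension $K$ of $k$. Every nonconstant section of $\pi_1(X)\to G_K$ comes from a unique point of $X(K^\perf)$.
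\end{bigtheorem}

We prove the three theorems at the same time for $\M_{g/k}$, $g\geq3$. In that case Theorem \ref{A} gives the $n$ sections $x_j$, which extends the profinite classification of \cite{LW1} to every field. Rigidity without a Galois action was known in characteristic zero for automorphisms of fundamental groups of universal curves, by work of Hoshi and Mochizuki \cite{HM} and Tsujimura \cite{Ts}. Theorem \ref{C} concerns homomorphisms that are not assumed to be open, or even tamely ramified.

Some condition on the moduli of $X$ is needed. If $k$ is algebraically closed and $K/k$ has transcendence degree one, then $G_K$ is free and the conclusion of Theorem \ref{B} fails. We do not treat families that fail to dominate the moduli stack. Nor do we classify the constant sections that can appear when the generic fiber is reducible, for example when a Weierstrass point is marked.

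\section{An outline of the proof}

A nonconstant section gives a homomorphism $\phi:G_{F(Y)}\to\pi_1(X)$ over $G_F$, where $F$ is a function field over $\bar k$ and $Y/F$ is a curve. We have to produce a morphism $Y\to X$.

First we show that $\phi$ kills inertia away from $p$. The usual argument uses cyclotomic weights. We replace it with Proposition \ref{fixed}: the monodromy of a non-isotrivial curve fixes no nontrivial pro-$\ell$ conjugacy class. This is an $\ell$-adic relative of Shiga's irreducibility theorem \cite{Sh}, and we deduce it from the hard Lefschetz theorem. It also excludes constant sections in Theorems \ref{A} and \ref{B}, by letting us specialize them to a curve with automorphisms.

Next we show that the abelianization of $\phi$ comes from a morphism $h$ from $Y$ to the Jacobian $J$ of $X$. The point is that $\phi$ is integral on the homology of dual graphs. Here we use the description of vertex and edge groups by the homology of covers, as in combinatorial anabelian geometry \cite{Mo2,HM}.

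Finally, for a local system $V$ on $X$ and a character $\chi$ of $\pi_1(J)$, we obtain an injection $H^1(X,V\otimes\chi)\to H^1(Y,\phi^*V\otimes h^*\chi)$. After reduction to a finite field, it forces a relation between Frobenius eigenvalues for many $\chi$. We show that such a relation can hold only if $h$ maps $Y$ to a translate of $\pm X$ and $\phi$ is the induced homomorphism. This step uses convolution groups, following Katz \cite{Katz}. The way of computing them, from the Sidon property of a curve in its Jacobian and Larsen's alternative, is that of Forey, Fres\'an and Kowalski \cite{FFK}. The idea of recovering a curve from $L$-functions of unramified characters appears in \cite{BV}.

\section{Fundamental groups of curves and their degenerations}

\subsection{Conventions}\label{conv}
Curves over fields are smooth, proper and geometrically connected unless we say otherwise. The letters $\ell$ and $r$ denote primes different from $p$, and $\Sigma$ a set of primes. We write $G^\Sigma$, $G^{(\ell)}$ and $G^{(p')}$ for the maximal pro-$\Sigma$, pro-$\ell$ and prime-to-$p$ quotients of a profinite group $G$. Over an algebraically closed field of constants we omit Tate twists.

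Let $X/F$ be a curve of genus at least two. Put $\bar X=X_{\bar F}$ and $\Pi_X=\pi_1(\bar X)$, and denote by $X_U$ the cover belonging to an open subgroup $U$. If $p\notin\Sigma$, then $\Pi_X^\Sigma$ is a pro-$\Sigma$ surface group and has trivial center. The group $\Pi_X^{(\ell)}$ computes the $\ell$-adic cohomology of $\bar X$, and its closed subgroups of infinite index are free. In particular, the centralizer of a nontrivial element of $\Pi_X^{(\ell)}$ is isomorphic to $\Z_\ell$. Automorphisms of $\bar X$ act faithfully on $H^1(\bar X,\Ql)$, and on $H^1(\bar X,\F_r)$ for $r\geq3$.

In characteristic $p$ the homotopy sequence of a family need not be exact on the left. To allow for this, call a closed subgroup $\cN\subset\Pi_X$ \emph{admissible} if it is normal in $\pi_1(X)$, is stable under $\iota$ when $X$ is hyperelliptic, and maps trivially to $U^{(p')}$ for every open subgroup $U\subset\Pi_X$ that contains it. The trivial subgroup is admissible.

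\begin{lemma}\label{adm}
\begin{enumerate}
\item If $X$ is the generic fiber of a smooth proper family $C\to T$ over a connected normal Deligne--Mumford stack, then the kernel of $\Pi_X\to\pi_1(C)$ is admissible.
\item If $\cN$ is admissible, every open subgroup of $\Delta=\Pi_X/\cN$ has trivial centralizer in $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only the last condition needs proof. If $U$ contains the kernel, then $X_U$ is the geometric generic fiber of a smooth proper family $C'\to T'$, with $C'$ finite \'etale over $C$. The prime-to-$p$ fundamental groups of the fibers of $C'\times_{T'}C'\to C'$, based at the diagonal, form a local system \cite[XIII, \S4]{SGA1}. So the conjugation action of $U$ on $U^{(p')}$ factors through $\pi_1(C')$. Since $U^{(p')}$ has trivial center, the claim follows.

(2) An element of the centralizer acts trivially on $H^1(U,\Ql)=H^1(X_U,\Ql)$ for all small open normal $U\subset\Delta$. Hence it lies in every such $U$.
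\end{proof}

\subsection{Stable reduction}
Suppose that $k$ is algebraically closed, that $F/k$ is finitely generated, and that $X$ has stable reduction at a divisorial valuation of $F/k$. Fix an inertia group $I\subset G_F$ and an element $\tau\in I$ that generates its tame quotient. Let $\Sigma$ be nonempty with $p\notin\Sigma$. Put $\Pi=\Pi_X^\Sigma$, and let $E_X$ be the extension of $G_F$ by $\Pi$ obtained from $\pi_1(X)$. By a \emph{lift} we mean a preimage of $\tau$ in $E_X$.

For $U\subset\Pi$ open, let $\cG_U$ be the dual graph of the stable reduction of $X_U$, and put $\cG_X=\cG_\Pi$. The group $\Pi$ acts on $\tilde\cG_X=\varprojlim\cG_U$, and $\cG_U=U\backslash\tilde\cG_X$. We use the following standard facts; see \cite[IX]{SGA7} and \cite{AMO,Mo2}.

\begin{enumerate}
\item[(a)] The stabilizer $\Pi_w$ of a vertex is the pro-$\Sigma$ fundamental group of the corresponding component with its nodes removed. The stabilizer $\Pi_e\cong\hat\Z^\Sigma$ of an edge is generated by a vanishing cycle. The group $\Pi$, with these subgroups, is the pro-$\Sigma$ completion of its topological model.
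\item[(b)] The inertia group $I_w\subset E_X$ of a vertex $w$ maps isomorphically to $I$ and centralizes $\Pi_w$. Let $\tau_w$ be the lift in $I_w$. If $e$ joins $w$ and $w'$, then $\tau_w^{-1}\tau_{w'}\in\Pi_e$.
\item[(c)] For $r\in\Sigma$, let $N$ be the logarithm of monodromy on $H_1(U,\Q_r)$. The vertex groups of $U$ span a direct summand of $H_1(U,\Z_r)$ with quotient $H_1(\cG_U,\Z_r)$, and its $\Q_r$-span is $\ker N$. The edge groups span a direct summand whose $\Q_r$-span is $\im N$.
\item[(d)] For vertices $w,w'$ there is a unique chain $[w,w']\in\varprojlim C_1(\cG_U,\Z_r)$ with boundary $w'-w$. The class of $\gamma\in U$ in $H_1(\cG_U,\Z_r)$ is the image of $[w,\gamma w]$.
\end{enumerate}

If $\gamma\in U$ commutes with a lift, then its class in $H_1(U,\Q_r)$ is fixed by a power of that lift. So the class lies in $\ker N$.

\begin{lemma}\label{vertex}
Let $\gamma\in\Pi$ generate a nontrivial pro-$r$ group. Suppose that its class in $H_1(U,\Q_r)$ lies in $\ker N$ (respectively $\im N$) for every open $U\ni\gamma$. Then $\gamma$ fixes a vertex (respectively an edge) of $\tilde\cG_X$.
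\end{lemma}

\begin{proof}
Otherwise there is an open normal subgroup $U_0\not\ni\gamma$ such that $\gamma$ fixes no vertex (edge) of $\cG_{U_0}$. Put $U=U_0\langle\gamma\rangle$. Every vertex (edge) group of $U$ has proper image in the cyclic $r$-group $U/U_0$. So a surjection $U/U_0\to\Z/r$ kills all these groups but not $\gamma$. This contradicts (c).
\end{proof}

\begin{lemma}\label{adjacent}
\begin{enumerate}
\item A lift that commutes with a nontrivial element of $\Pi_e$ centralizes $\Pi_e$.
\item If a lift centralizes both $\Pi_e$ and $\Pi_{e'}$, then the images of $e$ and $e'$ in each $\cG_U$ have a vertex in common.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $U$ \emph{rich} if each edge of $\cG_U$ has the same endpoints as at least three other edges. Rich subgroups are cofinal. Indeed, by (a) we may first arrange that the normalizations of all components have positive genus. We then take a cyclic \'etale cover of the stable fiber, of degree at least four, which is connected over each of them. If $U$ is rich and $e_1,e_2,e_3$ are distinct edges of $\cG_U$, some cycle passes once through $e_1$ and avoids $e_2$ and $e_3$. Intersection with a lift of this cycle is a homomorphism $U\to\hat\Z^\Sigma$. It is bijective on the edge groups over $e_1$ and trivial on those over $e_2$ and $e_3$. In particular, distinct edges of $\tilde\cG_X$ have stabilizers with trivial intersection.

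(1) Write the lift as $\sigma\tau_w$, with $w$ a vertex of $e$ and $\sigma\in\Pi$. Then $\Pi_e\cap\Pi_{\sigma e}\neq1$, so $\sigma\in\Pi_e$.

(2) Suppose that the images are disjoint in $\cG_U$. We may take $U$ rich. Choose $r\in\Sigma$ and vertices $w$ of $e$ and $w'$ of $e'$, and put $c=[w,w']$. The image of $c$ in $\cG_U$ has boundary $w'-w$, so modulo $r$ it is not supported on the images of $e$ and $e'$. Thus a third edge $e''$ has a unit coefficient.

Let $\alpha$ and $\beta$ generate $U\cap\Pi_e$ and $U\cap\Pi_{e'}$. There is a surjection $U\to A=(\Z/r)^2$ that takes $\alpha,\beta$ to a basis and kills the edge groups over $e''$. Let $U'$ be its kernel. The edges of $\cG_{U'}$ over $e''$ form a free $A$-orbit, and the part of $c$ on this orbit is a unit of the local ring $\Z_r[A]$. By (d), the class of $\alpha\beta\alpha^{-1}\beta^{-1}$ in $H_1(\cG_{U'},\Z_r)$ is $(\alpha-1)(1-\beta)c$, which is therefore nonzero. But this commutator commutes with a lift, so the class is zero by (c).
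\end{proof}

\begin{proposition}\label{tropical}
Let $Y/F$ be a second curve of genus at least two with stable reduction, and let $\phi:E_Y\to E_X$ be a continuous homomorphism over $G_F$.
\begin{enumerate}
\item $\phi$ maps the pro-$r$ part of each edge group into an edge group, or kills it.
\item If $\phi$ kills all edge groups, then $\phi(\Pi_Y^\Sigma)$ commutes with a lift.
\item The induced map $H_1(\cG_Y,\hat\Z^\Sigma)\to H_1(\cG_X,\hat\Z^\Sigma)$ takes $H_1(\cG_Y,\Z)$ into $H_1(\cG_X,\Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each open $U$, the map $H_1(\phi^{-1}U,\Q_r)\to H_1(U,\Q_r)$ commutes with $N$. With Lemma \ref{vertex} this proves (1). It also shows that the map in (3) exists.

Put $t_w=\phi(\tau_w)$ for each vertex $w$ of $\tilde\cG_Y$. By (b), $t_w$ does not change along an edge whose group is killed. Fix $w$. Since the graphs of all covers are connected, the elements $\gamma$ for which $\gamma w$ is joined to $w$ by a finite path are dense in $\Pi_Y^\Sigma$. In case (2) they satisfy $\phi(\gamma)t_w\phi(\gamma)^{-1}=t_{\gamma w}=t_w$. This proves (2), and the map in (3) is then zero.

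Suppose now that some edge group is not killed. Represent a given class in $H_1(\cG_Y,\Z)$ by a closed path that passes through such an edge, and lift it to a path from $w$ to $\gamma w$. By (1) and Lemma \ref{adjacent}(1), each edge of this path whose group is not killed gives an edge of $\tilde\cG_X$ whose group is centralized by the lifts $t_{w'}$ at both endpoints $w'$. List these edges of $\tilde\cG_X$ in order as $e_1,\dots,e_s$, and put $e_{s+1}=\phi(\gamma)e_1$. The groups of $e_i$ and $e_{i+1}$ are centralized by a common lift. By Lemma \ref{adjacent}(2), for every open normal $U$ the element $\phi(\gamma)$ moves some vertex of $\cG_U$ a distance at most $s+1$.

Apply this to the kernel of $\Pi\to H_1(\cG_X,\Z/m)$. We find that the class of $\phi(\gamma)$ modulo $m$ is represented by a closed path of length at most $s+1$. There are finitely many such paths, so one of them works for all $m$.
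\end{proof}

\section{Conjugacy classes with finite monodromy orbit}

In this section $k$ is algebraically closed and $F/k$ is finitely generated. A curve $X/F$ is \emph{isotrivial} if $\bar X$ can be defined over $k$. If $X$ has genus at least two and is not isotrivial, then neither are its \'etale covers. Otherwise a Galois closure would be defined over $k$ together with its automorphisms.

\begin{proposition}\label{fixed}
Let $X/F$ be a non-isotrivial curve of genus at least two. No nontrivial conjugacy class of $\Pi=\Pi_X^{(\ell)}$ is fixed by an open subgroup of $G_F$.
\end{proposition}

\begin{proof}
Suppose that the class of $\gamma\neq1$ is fixed by an open subgroup. We replace $F$ by finite extensions freely.

\emph{Step 1: reductions.} Choose an open normal $U_0\not\ni\gamma$ and replace $X$ by the cover belonging to $U_0\langle\gamma\rangle$. Then $\gamma$ is nonzero in $H_1(\Pi,\Ql)$. The outer action on $\Pi$ factors through the fundamental group of a smooth variety over which $X$ spreads out. By restricting to a curve in this variety along which the moduli vary, we may assume that $F=k(B)$ for a curve $B$. We may also assume that $X$ has a stable model $\cX\to B$, and that the centralizer $Z$ of $\gamma$ in $E_X$ surjects onto $G_F$.

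The surface $\cX$ has only singularities of type $A$, so it is rationally smooth. Its relative dualizing sheaf $\omega$ is ample, by the theorem of Arakelov and Szpiro \cite{Sz}. The hard Lefschetz theorem \cite[\S\S5.4, 6.2]{BBD} gives an injection
\begin{equation}\label{HL}
\omega\cup{}:H^1(\cX,\Ql)\hookrightarrow H^3(\cX,\Ql).
\end{equation}
Geometric monodromy is semisimple, so some invariant class in $H^1(\bar X,\Ql)$ is nonzero on $\gamma$. By the theorem of the fixed part \cite{De,BBD}, it extends to a class $u\in H^1(\cX,\Ql)$. We view $u$ as a character of $E_X$.

The group $Z\cap\Pi$ is isomorphic to $\Z_\ell$, and $Z$ centralizes it. Replace $\gamma$ by a generator of this group, and scale $u$ so that $u(\gamma)=1$. The group $u(Z)/\Z_\ell$ is a finite quotient of $G_F$, so we may assume that $u(Z)=\Z_\ell$.

\emph{Step 2: a family of circles in $\cX$.} For each closed point $b\in B$, Lemma \ref{vertex} gives a vertex $w_b$ of the graph at $b$ with $\gamma\in\Pi_{w_b}$. By (b), $I_{w_b}\subset Z$. Let $C_b$ be the corresponding component of the smooth locus of $\cX_b$, and let $\cX^\circ\subset\cX$ be the open subscheme with closed fibers $C_b$.

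For an open subgroup $U\subset E_X$ containing $Z$, normalize $\cX^\circ$ in the corresponding cover of $X$. The group $I_{w_b}$ acts unipotently on $H_1(\Pi)$, so its wild part acts trivially on $\Pi$, and hence on $U\backslash E_X$. The normalization is therefore tamely ramified, and it is \'etale with connected fiber wherever $\cX_b$ is smooth. By Abhyankar's lemma it is regular, and the components of each fiber are disjoint. Delete from each fiber all components except the one given by $w_b$. Since $I_{w_b}\subset U$, the result $\cX_U^\circ$ is \'etale over $\cX^\circ$. It is also affine over $\cX^\circ$, and its fiber at $b$ is the cover of $C_b$ belonging to $U\cap\Pi_{w_b}$.

Let $M=\varprojlim\cX_U^\circ$. Each geometric fiber of $M\to B$ is the pro-cover of $C_b$, or of $\bar X$, belonging to $\langle\gamma\rangle$. The character $u$ defines a $\Z_\ell$-torsor $M_0\to M$. The geometric fibers of $M_0\to B$ are universal pro-$\ell$ covers of hyperbolic curves, so they are acyclic for $\Z/\ell^m$. The morphism $M_0\times_B\cX\to\cX$ is quasi-compact and separated. It is locally acyclic, because it is pro-\'etale over a smooth morphism. By \cite[XV, 1.15]{SGA4} it induces an isomorphism on cohomology with coefficients in $\Z/\ell^m$.

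Write $H^*$ for $\Ql\otimes\varprojlim H^*(-,\Z/\ell^m)$. Let $u_1,u_2$ be the pullbacks of $u$ from the two factors of $M\times_B\cX$. The Hochschild--Serre spectral sequence of $M_0\to M$ shows that $H^*(M\times_B\cX)$ is free over $H^*(\cX)$ on $1$ and $u_1$. It is then also free on $1$ and $\epsilon=u_1-u_2$.

\emph{Step 3: the class of the graph.} The graph $\delta:M\to M\times_B\cX$ of $M\to\cX^\circ$ is a Cartier divisor. Its class satisfies $\delta^*[\delta]=-\delta^*\omega$. By the projection formula, $[\delta]\cup\alpha=0$ whenever $\delta^*\alpha=0$.

Write $[\delta]=z+\epsilon\cup c$ with $z\in H^2(\cX)$ and $c\in H^1(\cX)$. Since $\delta^*\epsilon=0$, we have $0=\epsilon\cup[\delta]=\epsilon\cup z$, and so $z=0$. It follows that $\delta^*\omega=-\delta^*(\epsilon\cup c)=0$. Hence
$$0=[\delta]\cup\omega=\epsilon\cup c\cup\omega .$$
Thus $c\cup\omega=0$, and $c=0$ by \eqref{HL}. So $[\delta]=0$. This is impossible, because $\delta$ has degree one on the fibers of $M\times_B\cX\to M$.
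\end{proof}

\section{Moduli stacks of hyperelliptic curves and a nonsplitting result}

From now on $\cS$ denotes either $\cH_{g/k}$ with $g\geq2$ or $\M_{g/k}$ with $g\geq3$, and ``generic'' refers to $\cS$. In the second case all mention of $\iota$ for generic curves is to be omitted. In every characteristic, $\cS$ is a smooth geometrically irreducible Deligne--Mumford stack of dimension at least three; see \cite{LL} for $\cH_g$.

For every $\ell\neq p$, its geometric monodromy is Zariski dense in $\Sp_{2g}$ over $\Ql$. This is due to A'Campo \cite{AC} for $p=0$, and to Katz and Sarnak \cite[\S\S10.1, 10.2]{KS} for $p>0$. The same density holds for a generic curve over any finitely generated extension $F$ of $\bar k$, since $G_F$ has open image in $\pi_1(\cS_{\bar k})$. In particular, a generic curve has no automorphisms other than $1$ and $\iota$.

\begin{lemma}\label{degen}
Let $k$ be algebraically closed, $F/k$ finitely generated, and $X/F$ generic. After a finite extension, $F/k$ has divisorial valuations $v_1$ and $v_2$ at which $X$ has stable reduction of the following types.
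\begin{enumerate}
\item At $v_1$: two smooth rational curves meeting in $g+1$ points.
\item At $v_2$: a curve of compact type with at least two components of positive genus.
\end{enumerate}
\end{lemma}

\begin{proof}
Both types occur in the closure of $\cH_g$. For (1), let $t\to0$ in $y^2+b(x)y=t$, where $b$ is separable of degree $g+1$. For (2) and $p\neq2$, let three branch points come together at the same rate. For $p=2$, use $y^2+y=tx^{2g+1}+x^{2g-1}$. This curve has $2$-rank zero, so its stable reduction at $t=0$ is of compact type, and one component has genus $g-1$.

Take a normal projective model of $F$ that maps onto the closure of $\cS$ in the coarse space $\overline M_g$. Choose a closed point above the desired stable curve. An exceptional divisor of its normalized blow-up gives the valuation.
\end{proof}

Let $\eta$ be the residual gerbe at the generic point of $\cS$. Thus $\pi_1(\eta)$ is the limit of the fundamental groups of the nonempty open substacks. Let $E^{(\ell)}$ be the geometrically pro-$\ell$ fundamental group of the universal curve. It is an extension of $\pi_1(\cS)$ by a pro-$\ell$ surface group $\Pi^{(\ell)}$.

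\begin{proposition}\label{nonsplit}
For every field $k$ there is a prime $\ell\neq p$ such that $\pi_1(\eta)\to\pi_1(\cS)$ does not lift to $E^{(\ell)}$.
\end{proposition}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $s$ be such a lift, for any $\ell$, and let $D$ be a prime divisor on an \'etale chart of $\cS$. The inertia group of $D$ maps under $s$ to $\Pi^{(\ell)}$, through its quotient $\Z_\ell(1)$. The decomposition group centralizes this quotient. So the conjugacy class of the image of a generator is fixed by $G_{k(D)}$. The curve over $k(D)$ is not isotrivial, and Proposition \ref{fixed} shows that the image is trivial. By purity of the branch locus, $s$ factors through $\pi_1(\cS)$.

We next choose $\ell$, a hyperelliptic curve $C/k$ of genus $g$, and a finite group $G$ of automorphisms of $C$. The group $G$ will have a normal subgroup $\langle\sigma\rangle$ of order $\ell$, and no fixed point on $C$. Below, the $c_i$ are distinct and nonzero.
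\begin{itemize}
\item If $p\neq2$, take $y^2=\prod_{i=0}^g(x^2-c_i)$, $\ell=2$ and $\sigma=\iota$. Let $G$ be generated by $\iota$ and $(x,y)\mapsto(-x,y)$.
\item If $p=2$ and $g+1$ has an odd prime factor $\ell$, take $y^2+y=\sum_{i=1}^{(g+1)/\ell}(x^\ell-c_i)^{-1}$. Let $\sigma$ be $x\mapsto\zeta_\ell x$ and $G=\langle\sigma,\iota\rangle$.
\item If $p=2$ and $g+1$ is a power of $2$, take $y^2+y=x^g+x^{-g}$ and a prime $\ell\mid g$. Let $\sigma$ be $x\mapsto\zeta_\ell x$, and let $G$ be generated by $\sigma$ and $x\mapsto1/x$.
\end{itemize}

Pull $s$ back along the morphism $BG\to\cS$ given by $C$. This lifts the action of $G$ to the universal pro-$\ell$ cover $\tilde C$. The element $\sigma$ has a fixed point on every finite $\sigma$-stable subcover. Otherwise it would be a torsion element in the pro-$\ell$ fundamental group of the quotient curve. So $\sigma$ has a fixed point on $\tilde C$.

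We claim that all its fixed points on $\tilde C$ lie over one point of $C$. The cover $\tilde C\to Q=C/\langle\sigma\rangle$ dominates every Galois $\ell$-cover of $Q$ that is branched, with index $\ell$, only at branch points of $C\to Q$. So it suffices, for distinct branch points $a$ and $a'$, to find such a cover that is ramified at $a$ but not at $a'$. If there is a third branch point $a''$, take a Kummer cover branched at $a$ and $a''$. If not, then $Q$ has positive genus. Take a connected \'etale cyclic cover $Q'\to Q$ of degree $\ell$, a Kummer cover of $Q'$ branched exactly at the $\ell$ points over $a$, and its Galois closure over $Q$. This proves the claim.

Since $G$ normalizes $\langle\sigma\rangle$, it fixes that point of $C$. This is a contradiction.
\end{proof}

\section{Twisted cohomology of curves over finite fields}

Fix an isomorphism $\Qlbar\cong\mathbb C$, where $\ell\nmid q$. Let $X/\F_q$ be a curve of genus $g\geq2$, embedded in its Jacobian $J$ by a rational point. Let $h:Y\to J$ be a nonconstant morphism from a curve. Terms involving $\iota$ are omitted if $X$ is not hyperelliptic. We are given two $\Qlbar$-sheaves with finite monodromy:
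\begin{itemize}
\item a geometrically irreducible lisse sheaf $V$ on $X$, of rank at least two, which is not geometrically isomorphic to $\iota^*V^\vee$;
\item a nonzero middle extension sheaf $W$ on $Y$ with no geometric constituent of rank one.
\end{itemize}
A character $\chi$ of $J(\F_{q^m})$ defines a rank one sheaf on $J$ by the Lang isogeny. Let $\alpha_1,\dots,\alpha_d$ and $\beta_1,\dots,\beta_{d'}$ be the eigenvalues of the $q^m$-Frobenius on $H^1(\bar X,V\otimes\chi)$ and $H^1(\bar Y,W\otimes h^*\chi)$. The other cohomology groups vanish, so $d$ and $d'$ do not depend on $\chi$. Note that $d\geq4$. Put
$$R=\prod_{i\neq j}\ \prod_{i',j'}\left(\frac{\alpha_i}{\alpha_j}-\frac{\beta_{i'}}{\beta_{j'}}\right).$$

\begin{proposition}\label{fourier}
Suppose that there is a finite set $\Sigma$ of primes such that $R=0$ for all $m$ and all $\chi$ of order prime to $\Sigma$.
\begin{enumerate}
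\item If $2d'<d(d-1)$, then $h(Y)$ is geometrically a translate of $X$ or of $-X$.
\item Suppose that $h=\pm f+a$ for a morphism $f:Y\to X$ and a point $a\in J(\F_q)$. Then $W$ has a geometric constituent in common with $f^*V'$, where $V'$ is one of $V$, $V^\vee$, $\iota^*V$, $\iota^*V^\vee$.
\end{enumerate}
\end{proposition}

\subsection{The convolution group}
Perverse sheaves on $J$, modulo those of Euler characteristic zero, form a Tannakian category under convolution \cite[Ch.~3]{FFK}. Its unit is the skyscraper sheaf at the origin. The objects $P=V[1](\frac12)$ and $P'=h_*W[1](\frac12)$ are semisimple and pure of weight zero. Let $G\subset\GL_d\times\GL_{d'}$ be the arithmetic Tannakian group of $P\oplus P'$. It is reductive, and we also write $P$ and $P'$ for its two given representations. Each irreducible representation $\rho$ of $G$ corresponds to a simple perverse sheaf $P_\rho$, pure of weight zero, which occurs in a convolution product of copies of $P$, $P'$ and their duals.

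By the K\"unneth formula, the cohomology of such a product twisted by any $\chi$ is concentrated in degree zero. By the decomposition theorem the same holds for its constituents, and those of Euler characteristic zero contribute nothing. So every $\chi$ gives a fiber functor $H^0(\bar J,-\otimes\chi)$. Frobenius then defines a conjugacy class $\theta_\chi$ in $G$, with eigenvalues $q^{-m/2}\alpha_i$ and $q^{-m/2}\beta_j$ of absolute value one, and
\begin{equation}\label{trace}
\tr\rho(\theta_\chi)=\sum_{x\in J(\F_{q^m})}t_\rho(x)\chi(x),
\end{equation}
where $t_\rho$ is the trace function of $P_\rho$. Fourier inversion shows that no constituent of $P'$ has Euler characteristic zero. In particular $d'>0$.

Call $\rho$ \emph{punctual} if $P_\rho$ has finite support. If $\rho$ is not punctual, the stalks of $P_\rho$ lie in negative degrees, and so
\begin{equation}\label{small}
t_\rho(x)=O(q^{-m/2})\quad\text{uniformly in }x\in J(\F_{q^m}).
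\end{equation}
If $\rho$ is punctual, then $t_\rho(0)$ is $0$ or $\lambda^m$ with $|\lambda|=1$, and $\lambda=1$ only for the trivial representation. Let $\Av$ denote the average over all characters of $J(\F_{q^m})$. By \eqref{trace}, the multiplicity of the trivial representation in any representation $\rho$ is the Ces\`aro limit in $m$ of $\Av\tr\rho(\theta_\chi)$.

For bounded functions $t,t'$ on $X(\F_{q^m})$, put
$$S_t(\chi)=q^{-m/2}\sum_xt(x)\chi(x),\qquad\langle t,t'\rangle=q^{-m}\sum_xt(x)\overline{t'(x)}.$$
Then $\Av|S_t|^2=\langle t,t\rangle$. Two linearly equivalent effective divisors of degree two are equal, unless both belong to the hyperelliptic pencil. Hence
\begin{equation}\label{moment}
\Av|S_tS_{t'}|^2=\langle t,t\rangle\langle t',t'\rangle+|\langle t,t'\rangle|^2+|\langle\bar t\circ\iota,t'\rangle|^2+O(q^{-m}).
\end{equation}
From now on $t$ is the trace function of $V$ and $S=S_t$. Let $\Ad\subset\End(P)$ be the space of endomorphisms of trace zero. Its character at $\theta_\chi$ is $|S(\chi)|^2-1$.

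We need one elementary remark. If $\Sigma_0$ is a finite set of primes and $m$ is a large prime, then
\begin{equation}\label{torsion}
J(\F_{q^m})\text{ and }J(\F_q)\text{ have the same $\Sigma_0$-primary part.}
\end{equation}
Indeed, the degree of a $\Sigma_0$-primary point divides a product of orders of groups $\GL_j(\Z/e)$, with $j\leq2g$ and $e$ a power of a prime in $\Sigma_0$. So its prime factors are bounded.

\begin{lemma}\label{big}
The group $G$ surjects onto $\mathrm{PGL}_d$, and $\Ad$ is irreducible and not punctual.
\end{lemma}

\begin{proof}
By \eqref{moment} and the Weil bounds, $\Av|S|^2\to1$ and $\Av|S|^4\to2$. Thus $\Av(|S|^2-1)^2\to1$, and $\Ad$ is irreducible. The Lie algebra of the image of $G$ in $\mathrm{PGL}_d$ is a subrepresentation of $\Ad$. So this image is finite or is all of $\mathrm{PGL}_d$.

The function $|S|^2$ is the Fourier transform of
$$c(a)=q^{-m}\sum_{x-y=a}t(x)\overline{t(y)}.$$
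We have $c(0)\to1$, and $c(a)=O(q^{-m})$ for $a\neq0$. If the support of $c$ had bounded size for infinitely many $m$, then $|S|^2$ would tend uniformly to $1$ along these $m$. This contradicts $\Av|S|^4\to2$. It follows that $\Ad$ is not punctual.

Suppose that the image is finite. Then $|S|^2$ takes values in a fixed finite set of algebraic integers. Let $\Sigma_0$ consist of the primes dividing $q$ or the norm of a difference of two distinct values. If $\chi'/\chi$ has order a power of a prime $r\notin\Sigma_0$, then $q^m|S(\chi)|^2$ and $q^m|S(\chi')|^2$ are congruent modulo a prime above $r$, and so are equal. Hence $c$ is supported on the $\Sigma_0$-primary part of $J(\F_{q^m})$. By \eqref{torsion} this is again impossible.
\end{proof}

\subsection{Proof of Proposition \ref{fourier}}
Let $\s\cong\mathfrak{sl}_d$ be the simple ideal of the Lie algebra of $G$ that maps onto $\mathfrak{pgl}_d$. As a representation of $G$ it is $\Ad$. We first show that $\s$ acts nontrivially on $P'$.

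Suppose not. Then $\SL_d\times1$ is a normal subgroup of $G$. Choose a maximal compact subgroup $G_c\supset\mathrm{SU}_d\times1$. The semisimple part of each $\theta_\chi$ is conjugate into $G_c$. Regard $R$ as a regular class function on $G$. On $G_c$ we can write $|R|^2$ as a finite sum $\sum c_\rho\tr\rho$. Let $R_0$ be the sum of the terms with $\rho$ trivial on $\SL_d$. Then
$$R_0(\theta)=\int_{\mathrm{SU}_d}|R(u\theta)|^2\,du.$$
The integrand never vanishes identically, so $R_0\geq\varepsilon>0$ on $G_c$. For each of the remaining $\rho$ we have $\Ad\subset\rho\otimes\rho^\vee$, so $\rho$ is not punctual.

Let $m$ be a large prime and average over the $\chi$ of order prime to $\Sigma$. By \eqref{trace} and \eqref{torsion}, the average of $\tr\rho(\theta_\chi)$ is the sum of $t_\rho$ over the $\Sigma$-primary part of $J(\F_q)$. For the remaining $\rho$ this tends to zero, by \eqref{small}. So the average of $|R|^2$ is at least $\varepsilon-o(1)$, contrary to the hypothesis. Thus $\s$ acts nontrivially on $P'$.

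(1) The only nontrivial irreducible representations of $\mathfrak{sl}_d$ of dimension less than $d(d-1)/2$ are the standard one and its dual. So $\Hom_\s(P,P')$ or $\Hom_\s(P^\vee,P')$ is nonzero. We treat the first case; the second is the same with $-X$ in place of $X$. For an irreducible $\rho\subset\Hom_\s(P,P')$, the representation $P\otimes\rho$ is a summand of $P'$. By \eqref{trace} and Fourier inversion, all trace functions of $P*P_\rho$ vanish off $h(Y)$. So the Euler characteristics of its stalks vanish off $h(Y)$.

Let $Z$ be the support of $P_\rho$. We claim that the Euler characteristic is nonzero at the generic points of $X+Z$. If $Z\neq J$, then $X\times Z\to X+Z$ is generically finite on each component, because $X$ generates $J$. The stalk is then nonzero and lies in one degree. If $Z=J$, the stalk is, up to a shift, the cohomology of a nonzero perverse sheaf on $X$. Its Euler characteristic is nonzero since $g\geq2$. Thus $X+Z\subset h(Y)$, which proves (1).

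(2) Let $W'$ be $f_*W$ or $f_*W^\vee$ according to the sign, and let $t'$ be its trace function. The character of $\End(P')$ at $\theta_\chi$ is $|S_{t'}(\chi)|^2$. If the conclusion fails, then neither $V$ nor $\iota^*V^\vee$ is a geometric constituent of $W'$. By \eqref{moment}, $\Av(|S|^2-1)|S_{t'}|^2\to0$. So $\Ad$ does not occur in $\End(P')$, and $\s$ acts trivially on $P'$. This is a contradiction. \qed

\section{Homomorphisms to the fundamental group of a generic curve}

Let $k$ be algebraically closed and $F/k$ finitely generated. Let $X/F$ be a generic curve with Jacobian $J$, let $\cN$ be admissible, and put $\Delta=\Pi_X/\cN$. Let $Y/F$ be a curve, and put $\G=G_{\bar F(Y)}$.

\begin{theorem}\label{hom}
Let $\phi:G_{F(Y)}\to\pi_1(X)/\cN$ be a continuous homomorphism over $G_F$. Suppose that $\G$ has nontrivial image in $\Pi_X^{(\ell)}$ for some $\ell\neq p$. Then, after replacing $F$ by a finite extension and $Y$ by a finite cover, there is a nonconstant morphism $f:Y\to X$ such that $\phi$ and $f_*$ are conjugate as homomorphisms $\G\to\Delta$.
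\end{theorem}

The proof occupies this section. The hypothesis survives the replacements because $\Pi_X^{(\ell)}$ is torsion free, and we make them freely. In particular, $Y$ has genus at least two, $X$ is embedded in $J$, and both curves have stable reduction at the valuations of Lemma \ref{degen}. For $U\subset\Delta$ open, let $Y_U\to\bar Y$ be the possibly ramified cover belonging to $\phi^{-1}(U)\subset\G$.

\subsection{The abelianization of $\phi$}

\begin{lemma}\label{unram}
For every open $U\subset\Delta$ and every $r\neq p$, the map $\phi^{-1}(U)\to U^{(r)}$ factors through $\pi_1(Y_U)$. The map $\G\to\Pi_X^{(p')}$ factors through $\Pi_Y$.
\end{lemma}

\begin{proof}
Let $I_y\subset\G$ be an inertia group. The map $I_y\cap\phi^{-1}(U)\to U^{(r)}$ factors through $\Z_r(1)$. Since $F$ contains all roots of unity, an open subgroup of the decomposition group centralizes its image. The conjugacy class of a generator of the image is thus fixed by an open subgroup of $G_F$. Proposition \ref{fixed}, applied to a model of $X_U$, shows that the image is trivial.

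The image of $I_y$ in $\Pi_X^{(p')}$ is procyclic. If it were nontrivial, it would survive in a cyclic quotient of an open subgroup containing it. We have just excluded this.
\end{proof}

\begin{proposition}\label{abelian}
After a replacement as above, there is a nonconstant morphism $h:Y\to J$ that induces the same map $H_1(\bar Y,\Z_r)\to H_1(\bar X,\Z_r)$ as $\phi$, for every $r\neq p$.
\end{proposition}

\begin{proof}
Denote the map induced by $\phi$ by $\phi_r$. We work at the valuation $v_1$.

We first show that $\phi_\ell\neq0$. Suppose that $\phi_\ell=0$, and let $H\neq1$ be the image of $\G$ in $\Pi=\Pi_X^{(\ell)}$. The edge groups of $X$ inject into homology. By Proposition \ref{tropical}(1),(2) with $\Sigma=\{\ell\}$, the group $H$ commutes with a lift. By Lemma \ref{vertex}, each element of $H$ lies in a vertex group.

Let $j$ be maximal such that $H$ lies in the $j$th term of the lower central series of $\Pi$. The graded quotients are torsion free \cite{La}, so $H$ spans a nonzero subspace $H_j$ of $\mathrm{Gr}^j\Pi\otimes\Ql$. This subspace is stable under monodromy, and hence under $\Sp_{2g}$. Topologically, $X$ is the double of a sphere with $g+1$ holes, so each vertex group is a retract of $\Pi$. It follows that $H_j$ lies in the span of the $j$-fold brackets of elements of the Lagrangian spanned by the vanishing cycles. A cocharacter of $\Sp_{2g}$ with weight one on this Lagrangian then has weight $j$ on $H_j$. This is impossible, since $\Sp_{2g}$ acts trivially on $\det H_j$.

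Let $J_Y$ be the Jacobian of $Y$, and assume that all homomorphisms $J_Y\to J$ are defined over $F$. Put $\mathsf H_r=\Hom_{G_F}(V_rJ_Y,V_rJ)$. A nonzero element of $\mathsf H_r$ is surjective, since $V_rJ$ is irreducible. Therefore the map
\begin{equation}\label{graphmap}
\mathsf H_r\to\Hom\big(H_1(\cG_Y,\Q_r),H_1(\cG_X,\Q_r)\big)
\end{equation}
is injective.

Descend the curves and the valuation to a function field $F_0$ over a finitely generated subfield $k_0\subset k$. Then $G_{F_0}$ acts on $\mathsf H_r$ through $G_{k_0}$. The decomposition group of $v_1$ has open image in $G_{k_0}$, and it acts on the two graphs through a finite group. By \eqref{graphmap}, $G_{F_0}$ acts on $\mathsf H_r$ through a finite group. The Tate conjecture for homomorphisms of abelian varieties holds over every finitely generated field \cite{FW,Za}. It gives $\mathsf H_r=\Hom(J_Y,J)\otimes\Q_r$.

By the functoriality of the toric parts of N\'eron models, the maps \eqref{graphmap} come from a single $\Q$-linear injection. By Proposition \ref{tropical}(3), with $\Sigma$ the set of all primes different from $p$, the images of the $\phi_r$ are all given by one integral matrix. So one element $\varphi\in\Hom(J_Y,J)\otimes\Q$ induces all the $\phi_r$, and $\varphi\neq0$. Choose $m\geq1$ such that $m\varphi$ is a homomorphism. Pull back $[m]:J\to J$ along the composite $Y\to J_Y\xrightarrow{m\varphi}J$, and replace $Y$ by the normalization of a reduced component. Its projection to $J$ is the required $h$.
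\end{proof}

Let $\Theta$ be the principal polarization of $J$. Its class is a sum of products of classes of degree one, and it has degree $g$ on $X$. So for every $r\neq p$, the map induced by $\phi$ on $H^2(-,\Z_r)$ has degree $\deg(h^*\Theta)/g$. Hence $\pi_1(Y_U)\to U^{(r)}$ has degree
$$d_U=\frac{\deg(h^*\Theta)}{g}\cdot\frac{[\G:\phi^{-1}U]}{[\Delta:U]}\in\Q_{>0}.$$
By Poincar\'e duality,
\begin{equation}\label{inj}
\phi^*:H^1(X_U,\Lambda)\to H^1(Y_U,\Lambda)\quad\text{is injective}
\end{equation}
for $\Lambda=\Qlbar$, and for $\Lambda=\F_r$ when $d_U$ is a unit at $r$.

\subsection{A supply of local systems}\label{supply}
In the hyperelliptic case let $\tilde\Delta=\pi_1([\bar X/\iota])/\cN$, which contains $\Delta$ with index two. Otherwise let $\tilde\Delta=\Delta$. Fix $m_0\geq2$ such that $\G$ has nontrivial image in $H_1(\bar X,\Z/\ell^{m_0})$. Let $U$ be an open normal subgroup of $\tilde\Delta$ that lies in the kernel of $\Delta\to H_1(\bar X,\Z/\ell^{m_0})$. Put $G=\Delta/U$ and $\tilde G=\tilde\Delta/U$. These are groups of automorphisms of $X_U$. Choose a prime $r\neq p$ such that $r>10|G|^2$ and $d_U$ is a unit at $r$.

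Let $Z$ be the stable reduction of $X_U$ at $v_2$. The covering map extends to the stable models \cite[Prop.~4.4]{LiL}, so $Z$ has two components $Z_1$ and $Z_2$ of positive geometric genus. Put
$$A=H^1(Z,\F_r)\subset H^1(X_U,\F_r).$$
This subspace is stable under $\tilde G$ and contains its orthogonal complement. As $r\nmid|\tilde G|$, an element that acts on $A$ by $\pm1$ acts on all of $H^1(X_U,\F_r)$ by the same sign. So $\tilde G$ acts faithfully on $A$. No element of $\tilde G\setminus G$ acts on $A$ by $-1$. Such an element would be central, whereas it acts by $-1$ on the quotient $H_1(\bar X,\Z/\ell^{m_0})$ of $G$.

Call $\psi\in A$ \emph{general} if
\begin{itemize}
\item its stabilizer in $G$ is trivial,
\item $\sigma\psi\neq-\psi$ for all $\sigma\in\tilde G\setminus G$, and
\item it is nonzero on the normalizations of $Z_1$ and $Z_2$.
\end{itemize}
The elements that are not general lie in at most $2|G|+2$ proper subspaces of $A$.

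View a general $\psi$ as a character $U\to\Qlbar^\times$. Let $V=\Ind_U^\Delta\psi$, and let $W$ be the middle extension sheaf on $\bar Y$ given by the representation $\phi^*V$ of $\G$. By Mackey's criterion, $V$ is irreducible and is not isomorphic to $\iota^*V^\vee$. Also $W$ has no constituent of rank one. Otherwise $\phi^*(\sigma\psi)$ would be $\G$-invariant for some $\sigma\in G$. By \eqref{inj}, $\sigma\psi$ would then be fixed by the nontrivial image of $\G$ in $G$.

\begin{proposition}\label{transfer}
For general $\psi$, statements (1) and (2) of Proposition \ref{fourier} hold for $V$, $W$ and $h$ over $\bar F$.
\end{proposition}

\begin{proof}
Let $\chi$ be a character of $\pi_1(\bar J)$ of finite order prime to $p$ and $r$. Put
$$H_V=H^1(\bar X,V\otimes\chi),\qquad H_W=H^1(\bar Y,W\otimes h^*\chi).$$
We have $\phi^*\chi=h^*\chi$. Apply \eqref{inj} to an open normal subgroup that trivializes $V\otimes\chi$, tensor with $V\otimes\chi$, and take invariants. This gives an injection $H_V\to H_W$. Any two models of a sheaf with finite monodromy agree over a finite extension of $F$. So the Lie algebra of the monodromy action of $G_F$ on $H_V\oplus H_W$ is well defined. Let $\m\subset\End H_V\oplus\End H_W$ be its $\Qlbar$-span. Since $\phi$ is defined on $G_{F(Y)}$, the injection is $\m$-linear. Hence $\m$ injects into $\End H_W$.

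We claim that the image $\m_V$ of $\m$ in $\End H_V$ contains a nonzero nilpotent element. We have $H_V=H^1(X_U,\psi\chi)$. The character $\psi\chi$ comes from a local system on $Z$, because $\psi\in A$ and $X$ has reduction of compact type. Apply the Picard--Lefschetz formula to the corresponding cyclic cover. It shows that the rank of the logarithm of monodromy at $v_2$ on $H_V$ is the dimension of the cokernel of
$$\bigoplus_{Z'}H^0(Z',\psi\chi)\to\bigoplus_{\text{nodes }z}(\psi\chi)_z,$$
where $Z'$ runs over the normalized components of $Z$. The terms for $Z_1$ and $Z_2$ vanish, since $\chi$ has order prime to $r$. The number of nodes is at least the number of components minus one. So the cokernel is nonzero, which proves the claim.

We now reduce to a finite field, in a way that does not depend on $\chi$. Choose a Galois \'etale cover $X'\to X$ that trivializes $V$ and $\iota^*V$. Choose a Galois cover $Y'\to Y$ that trivializes $W$, and in case (2) also the sheaves $f^*V'$. After enlarging $F$, descend these data to a function field $F_0$ over a finitely generated $k_0\subset k$, so that $G_F$ has image $G_{F_0\bar k_0}$ in $G_{F_0}$. Spread them out over a regular scheme $\cB$ of finite type over $\Z[1/\ell]$ with function field $F_0$. Shrink $\cB$ so that, in every fiber, all four curves are smooth and geometrically connected, the covers are Galois with the same groups, and $h$ is nonconstant. We may also assume that $X$ is hyperelliptic in a fiber only if it is so generically, and likewise for the property that $h(Y)$ is a translate of $\pm X$.

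Let $b\in\cB$ be a closed point, with residue field $\F_q$. All the conditions on constituents concern representations of the two Galois groups, so they are the same at $b$ as over $\bar F$. It remains to verify the hypothesis of Proposition \ref{fourier} at $b$. We do so with $\Sigma$ consisting of $r$ and the characteristic of $\F_q$.

A character of $J_b(\F_{q^m})$ of order $e$ prime to $\Sigma$ gives a character $\chi$ of $J[e]$ that is fixed by the $q^m$-Frobenius $\Phi$ at $b$. The stabilizer of $\chi$ in $\pi_1(\cB[1/e])$ acts on $H_V\oplus H_W$, through the cohomology of the pullbacks of $X'$ and $Y'$ under $[e]:J\to J$. By smooth and proper base change, $\Phi$ has the eigenvalues $\alpha_i$ and $\beta_j$. The image of $G_F$ in $\pi_1(\cB[1/e])$ is normal, so $\Phi$ normalizes $\m$. As $\m$ injects into $\End H_W$, each eigenvalue of conjugation by $\Phi$ on $\m_V$ is a ratio $\beta_{i'}/\beta_{j'}$.

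If two of the $\alpha_i$ coincide, then $R=0$. If not, the centralizer of $\Phi$ in $\End H_V$ contains no nonzero nilpotent element. So some $\alpha_i/\alpha_j$ with $i\neq j$ is an eigenvalue on $\m_V$, and again $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
First take $U$ to be the kernel of $\Delta\to H_1(\bar X,\Z/\ell^m)$. Then $V$ has monodromy of order prime to $p$, so $W$ is lisse by Lemma \ref{unram}. Thus $d=|G|(2g-2)$ and $d'=|G|(2g_Y-2)$, where $g_Y$ is the genus of $Y$. For large $m$ we have $2d'<d(d-1)$. By Proposition \ref{transfer}, $h=\pm f+a$ for a nonconstant morphism $f:\bar Y\to\bar X$ and a point $a\in J(\bar F)$. Enlarge $F$ so that both are defined over it.

Now let $U$ be any subgroup as in \S\ref{supply}. Put $\G'=\phi^{-1}(U)\cap f_*^{-1}(U)$, an open normal subgroup of $\G$. For general $\psi$, apply statement (2) and restrict the common constituent to $\G'$. We find $\sigma\in G$, $\sigma'\in\tilde G$ and a sign such that
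$$\phi^*(\sigma\psi)=\pm f^*(\sigma'\psi)\quad\text{in }\Hom(\G',\F_r).$$
These are at most $4|G|^2$ linear conditions on $\psi$. A vector space over $\F_r$ is not a union of $r$ or fewer proper subspaces. So one of the conditions holds on all of $A$.

Conjugate $\phi$ by an element of $\Delta$ and $f_*$ by an element of $\tilde\Delta$, so that $\phi^*=\pm f^*$ as maps $A\to\Hom(\G',\F_r)$. This map is injective, by \eqref{inj} and because the index of $\G'$ in $\phi^{-1}(U)$ is prime to $r$. It is $\G$-equivariant when $\G$ acts on $A$ through $\phi$, and also when $\G$ acts through $f_*$. As $G$ acts faithfully on $A$, the two homomorphisms $\G\to G$ agree.

Thus $\phi$ and $f_*$ are $\tilde\Delta$-conjugate modulo every small $U$. By compactness they are $\tilde\Delta$-conjugate. So $\phi$ is $\Delta$-conjugate to $f_*$ or to $(\iota f)_*$.
\end{proof}

\section{The sections of the universal hyperelliptic curves}

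We prove Theorems \ref{C} and \ref{B} more generally for sections $s$ of $\pi_1(X)/\cN\to G_K$, where $\cN$ is admissible. The passage from a normal subgroup to all of $G_K$ by means of trivial centralizers is also used in \cite{LW1}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\tilde X\to X_{\bar K}$ be the pro-cover with group $\Delta$. Through $s$, the group $G_K$ acts on $\tilde X(\bar K)$. The section $s$ comes from $x\in X(K^\perf)$ exactly when $G_K$ fixes a point above $x$. So we must show that $G_K$ has a unique fixed point.

Let $\Omega$, $X_0$, $L$ and $\ell$ be as in the definition of a nonconstant section. A nontrivial finite quotient of the image of $G_L$ in $\Pi_X^{(\ell)}$ defines a Galois extension $L'/L$. By Bertini's theorem there is a subfield $\Omega\subset F_1\subset L$ such that $L/F_1$ has transcendence degree one and $L'/F_1$ is regular. Then $\G=G_{L\bar F_1}$ still has nontrivial image in $\Pi_X^{(\ell)}$.

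Choose a finitely generated extension $F$ of $\bar k$ with $\bar F=\bar F_1$, large enough that the following hold: $X_0$ is defined over $F$; we have $L\bar F_1=\bar F(Y)$ for a curve $Y/F$; and $F(Y)$ is a finite extension of $K\bar k$ over which the isomorphism $X\cong X_0$ is defined. Then $s$ gives a homomorphism $\phi:G_{F(Y)}\to\pi_1(X_0)/\cN$ as in Theorem \ref{hom}. By that theorem, an open subgroup of $\G$ fixes a point $\tilde x$. It lies over the point of $X(\bar K)$ given by a nonconstant morphism $f$.

We claim that $\tilde x$ is the only point whose stabilizer in $\G$ is open. Let $\tilde x'$ be another. It lies over a morphism $f'$ from a finite cover of $\bar Y$ to $\bar X_0$, and on a common cover $f$ and $f'$ induce the same map on $\ell$-adic homology. So they differ by a translation of the Jacobian. This translation preserves $\bar X_0$ and acts trivially on its cohomology, so $f=f'$. Then $\tilde x'=\sigma\tilde x$ with $\sigma\in\Delta$. The element $\sigma$ centralizes the image under $f_*$ of an open subgroup of $\G$. This image is open in $\Delta$, so $\sigma=1$ by Lemma \ref{adm}(2).

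Since $\G$ is normal in $G_{F(Y)}$, the claim shows that $G_{F(Y)}$ fixes $\tilde x$. So $\tilde x$ is the only point whose stabilizer in $G_{K\bar k}$ is open. Since $G_{K\bar k}$ is normal in $G_K$, the point $\tilde x$ is the unique fixed point of $G_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $L$ be the function field of the reduced geometric generic fiber of $T\to\cS$. Since this fiber is irreducible, there is an exact sequence
$$1\to G_L\to G_K\to\pi_1(\eta)\to1.$$
Take $\ell$ as in Proposition \ref{nonsplit}. A section gives a homomorphism $G_K\to E^{(\ell)}$ over $\pi_1(\cS)$, and by that proposition it is nontrivial on $G_L$. So every section is nonconstant, and Theorem \ref{C} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $n=0$ the result follows from Proposition \ref{nonsplit}. Let $n\geq1$. The generic $n$-pointed curve has no nontrivial automorphisms, so it is a curve $X$ over the function field $K$ of the moduli stack. Theorem \ref{B} applies to it, with $L=\Omega(X_0^n)$.

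We first determine $X(K^\perf)$. The section of a point $x\in X(K^\perf)$ is nonconstant, so $x\in X_0(L^\perf)$ depends on one of the $n$ variables, say the $j$th. Over an algebraic closure of the function field of the other factors, $x$ is a nonconstant morphism from a purely inseparable cover of $X_0$ to $X_0$. It is a power of Frobenius followed by a separable morphism, and the latter is an isomorphism by the Hurwitz formula. A generic curve is not isomorphic to any of its nontrivial Frobenius twists. So $x$ is obtained from $x_j$ by an automorphism of $X_0$, that is, $x=x_j$ or $x=\iota x_j$. These points extend over $T$, and they are therefore all the sections of $\cC_T\to T$.

Let $\cN$ be the kernel of $\Pi_X\to\pi_1(\cC_T)$, which is admissible by Lemma \ref{adm}(1). The homotopy sequence identifies $\pi_1(X)/\cN$ with the pullback of $\pi_1(\cC_T)\to\pi_1(T)$ along the surjection $G_K\to\pi_1(T)$. So $\Sect(\cC_T/T)$ injects into the set of $\Delta$-conjugacy classes of sections of $\pi_1(X)/\cN\to G_K$. By Theorem \ref{B} for this $\cN$, the latter set is in bijection with $X(K^\perf)$. Each of its elements comes from a section over $T$, and the theorem follows.
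\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} N.~A'Campo: {\em Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979), 318--327.

\bibitem{AMO} M.~Asada, M.~Matsumoto, T.~Oda: {\em Local monodromy on the fundamental groups of algebraic curves along a degenerate stable curve}, J. Pure Appl. Algebra 103 (1995), 235--283.

\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne: {\em Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BV} J.~Booher, J.~F.~Voloch: {\em Recovering algebraic curves from $L$-functions of Hilbert class fields}, Res. Number Theory 6 (2020).

\bibitem{Chen} L.~Chen: {\em The universal $n$-pointed surface bundle only has $n$ sections}, arXiv:1611.04624.

\bibitem{De} P.~Deligne: {\em La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{EK} C.~Earle, I.~Kra: {\em On sections of some holomorphic families of closed Riemann surfaces}, Acta Math. 137 (1976), 49--79.

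\bibitem{FW} G.~Faltings, G.~W\"ustholz et al.: {\em Rational points}, Vieweg, 1984, Chapter VI.

\bibitem{FFK} A.~Forey, J.~Fres\'an, E.~Kowalski: {\em Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem{Hain} R.~Hain: {\em Rational points of universal curves}, J. Amer. Math. Soc. 24 (2011), 709--769.

\bibitem{HM} Y.~Hoshi, S.~Mochizuki: {\em Topics surrounding the combinatorial anabelian geometry of hyperbolic curves I: inertia groups and profinite Dehn twists}, Adv. Stud. Pure Math. 63 (2012), 659--811.

\bibitem{Hu} J.~Hubbard: {\em Sur la non-existence de sections analytiques \`a la courbe universelle de Teichm\"uller}, C. R. Acad. Sci. Paris 274 (1972), A978--A979.

\bibitem{Katz} N.~Katz: {\em Convolution and equidistribution}, Ann. of Math. Studies 180, Princeton, 2012.

\bibitem{KS} N.~Katz, P.~Sarnak: {\em Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloquium Publications 45, 1999.

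\bibitem{La} J.~Labute: {\em On the descending central series of groups with a single defining relation}, J. Algebra 14 (1970), 16--23.

\bibitem{LL} O.~Laudal, K.~L{\o}nsted: {\em Deformations of curves I. Moduli for hyperelliptic curves}, Lecture Notes in Math. 687, Springer, 1978, 150--167.

\bibitem{LiL} Q.~Liu, D.~Lorenzini: {\em Models of curves and finite covers}, Compositio Math. 118 (1999), 61--102.

\bibitem{LW1} M.~Luo, T.~Watanabe: {\em The section conjecture for generic pointed curves}, arXiv:2610.24986.

\bibitem{LW2} M.~Luo, T.~Watanabe: {\em The section conjecture over function fields of powers of curves}, arXiv:2612.41407.

\bibitem{Mo1} S.~Mochizuki: {\em The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem{Mo2} S.~Mochizuki: {\em A combinatorial version of the Grothendieck conjecture}, Tohoku Math. J. 59 (2007), 455--479.

\bibitem{SGA1} A.~Grothendieck et al.: {\em SGA 1}, Lecture Notes in Math. 224, Springer, 1971.

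\bibitem{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier: {\em SGA 4, Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{SGA7} A.~Grothendieck et al.: {\em SGA 7 I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem{Sh} H.~Shiga: {\em On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997), 541--549.

\bibitem{Sz} L.~Szpiro: {\em Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981), 44--78.

\bibitem{Ts} S.~Tsujimura: {\em Geometric version of the Grothendieck conjecture for universal curves over Hurwitz stacks: a research announcement}, RIMS K\^oky\^uroku Bessatsu B83 (2020), 217--233.

\bibitem{W1} T.~Watanabe: {\em On the sections of universal hyperelliptic curves}, arXiv:1609.04124.

\bibitem{W2} T.~Watanabe: {\em Remarks on the sections of universal hyperelliptic curves}, arXiv:2306.06278.

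\bibitem{Za} Yu.~Zarhin: {\em Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. 12 (2014), 659--674.

\end{thebibliography}
\end{document}
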